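\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}

\makeatletter
\renewcommand{\@seccntformat}[1]{{\csname the#1\endcsname}.\hspace{0.3em}}
\makeatother

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{FT*}{Floer's theorem}
\newtheorem*{CT*}{Compactness theorem}
\newtheorem*{RT*}{Reduction theorem}
\theoremstyle{definition}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\newcommand{\symp}{\mathit{Symp}}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title{On the symplectic monodromy and good reduction\\ of surfaces of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a one-parameter family of complex surfaces with ample canonical bundle has potentially good reduction if and only if its monodromy has finite order in the symplectic mapping class group. It follows that every non-isotrivial smooth family of such surfaces, over a base which need not be compact, has infinite symplectic monodromy. In particular, a family over a simply connected variety is a product.
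\end{abstract}

\section{Statement and discussion of results}
\subsection{}
Let $M$ be a {\it canonically polarised surface}, that is, a smooth connected complex projective surface whose canonical class $K$ is ample. The K\"ahler forms in the class $K$ make up a convex set. Thus $M$ carries a preferred symplectic form $\omega$ with $[\omega]=-c_1(M)$, defined up to isotopy; cf.~\cite{Cat}. We give the group $\symp(M)$ the $C^\infty$-topology and call $\pi_0\symp(M)$ the {\it symplectic mapping class group}.

Varieties are complex, reduced, connected and quasi-projective, and their fundamental groups are the topological ones. By a {\it family} we mean a smooth projective morphism $X\to B$ onto a variety, whose fibres are canonically polarised surfaces. By Moser's theorem a family is a bundle with structure group $\symp(M)$, where $M$ is any fibre. Hence it has a {\it symplectic monodromy}
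$$
\rho:\pi_1(B)\longrightarrow\pi_0\symp(M).
$$

For a generic compatible almost complex structure $J$ the manifold $M$ has no rational $J$-curves. Kokarev~\cite{Kok} showed that the absence of such curves constrains the $2$-cycles in $\symp(M)$. Here we use it to show that $\pi_0\symp(M)$ detects every degeneration of the complex structure.

Let $T$ be a smooth curve and $0\in T$. A family over $T\setminus\{0\}$ has {\it potentially good reduction} at $0$ if, after a finite base change, it extends to a family across a point lying over $0$. Our main result is the following.

\begin{theorem}
\label{Main}
A family of canonically polarised surfaces over $T\setminus\{0\}$ has potentially good reduction at $0$ if and only if its monodromy around $0$ has finite order in $\pi_0\symp(M)$.
\end{theorem}

This is an analogue of the N\'eron--Ogg--Shafarevich criterion for abelian varieties~\cite{ST} and of its version for curves~\cite{Oda}, where the monodromy acts on the first homology and on the fundamental group respectively. We make no assumption on the singularities of the limit or on the topology of $M$. The criterion leads to a global statement.

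\begin{theorem}
\label{Global}
A family $X\to B$ of canonically polarised surfaces whose symplectic monodromy has finite image becomes a product after a finite \'etale base change. In particular, if $B$ is simply connected, then $X\simeq B\times M$.
\end{theorem}

Thus the moduli stack of canonically polarised surfaces has large fundamental group: for any non-isotrivial family, the image of $\pi_1(B)$ in the fundamental group of the stack is infinite.

\begin{corollary}
\label{MCG}
Let $M$ be a canonically polarised surface, and let $\mathcal M$ be its connected component in the moduli space of such surfaces. Then:
\begin{itemize}
\item[(i)] if $\mathcal M$ is not a point, the group $\pi_0\symp(M)$ is infinite;
\item[(ii)] if $\mathcal M$ is not compact, this group has an element of infinite order.
\end{itemize}
\end{corollary}

\begin{example}
Suppose that $p_g(M)=0$. Then $b_1(M)=0$ and the intersection form is negative definite on $K^\perp$. Hence $\symp(M)$ acts on $H^*(M,\mathbb Z)$ through a finite group, and the period map is constant. On the other hand, $\dim\mathcal M\geqslant 10-2K^2$. So if $K^2\leqslant 4$, as for the Godeaux and Campedelli surfaces with ample $K$, infinitely many symplectic mapping classes act trivially on cohomology.
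\end{example}

\begin{example}
The smooth mapping class group cannot be used in Theorem~\ref{Main}: if a family acquires a node, its monodromy has finite order up to smooth isotopy, by simultaneous resolution. In Theorem~\ref{Global} it is not enough for the fibres to be of general type: the blow-ups of a quintic surface $S$ at a moving point vary non-trivially over the simply connected base $S$.
\end{example}

\subsection{}
Theorem~\ref{Main} rests on a numerical criterion. A {\it semistable degeneration} is a projective morphism $f:Z\to\Delta$ with connected fibres from a smooth threefold to a disc, which is a submersion over $\Delta\setminus\{0\}$ and whose central fibre $Z_0=Z_1+\dots+Z_m$ is a reduced divisor with simple normal crossings.

\begin{theorem}
\label{Gap}
Let $f:Z\to\Delta$ be a semistable degeneration with $m\geqslant2$, and let $b_1\leqslant b_2\leqslant\dots\leqslant b_m$ be rational numbers such that $K_Z-\sum b_iZ_i$ is $f$-ample. If
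$$
b_2<b_1+1,
$$
then the monodromy of $f$ is not symplectically isotopic to the identity.
\end{theorem}

The constant $1$ is sharp. Indeed, blowing up a smooth connected curve in the central fibre of $M\times\Delta$ gives trivial monodromy and $b_2-b_1=1+\varepsilon$ for any small rational $\varepsilon>0$.

To prove Theorem~\ref{Gap} we count pseudo-holomorphic planes which cross the central fibre in a prescribed component $Z_k$. Each count is a cocycle in the Floer complex of the monodromy. For $k=1,2$ the leading term comes from an explicit solution of zero energy. An index estimate then shows that these two cocycles stay independent modulo the action of $H^2(M)$ and $H^4(M)$, which is impossible for the Floer cohomology of the identity. Taking the $b_i$ close to the discrepancies over the stable model, we find that trivial monodromy allows only Du Val singularities in the limit. These are excluded by the associativity of the quantum product.

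We now describe the earlier work and the ideas we borrow. Seidel~\cite{Se2,Se3} proved that squared Dehn twists are symplectically non-trivial in many $4$-manifolds; this concerns a single node. The use of the module structure on Floer cohomology, and of counts of sections over a singular fibre, is his. Kronheimer~\cite{Kr} detected families of symplectic forms by the exceptional curve of a simultaneous resolution; see also~\cite{Sm}. The relation between indices of fixed points and discrepancies is due to McLean~\cite{McL}, who considered isolated hypersurface singularities. His model of the monodromy, and that of~\cite{FP}, are symplectic versions of a construction of A'Campo~\cite{AC}; Lemma~\ref{Orbits} is a short substitute for them. Isolating explicit solutions by an energy identity is also the method of~\cite{Kok}.

Isotriviality was known over rational and elliptic curves, over $\mathbb C$ and $\mathbb C^*$, and more generally over special varieties~\cite{Mig,Kov,VZ,Taji}. These results do not apply to simply connected bases of log general type. When $B$ is compact, Theorem~\ref{Global} can be deduced from McDuff's work on Hamiltonian loops~\cite{McD2} and the positivity of the relative canonical class. Lemma~\ref{WDVV} is a variant of her calculations. The main content of Theorem~\ref{Global} is the non-compact case.

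Our results are limited to surfaces. We use the dimension to avoid bubbling, and to resolve canonical singularities simultaneously. We do not know whether Theorems~\ref{Main} and~\ref{Global} hold in higher dimensions.

\section{Preliminaries}
\subsection{Floer cohomology of a mapping torus}
\label{FloerSect}
Let $(M,\omega)$ be a closed symplectic $4$-manifold with $[\omega]=-c_1(M)$. A class $A$ represented by a non-constant $J$-sphere has $c_1(A)\leqslant-1$. The expected dimension of the space of simple spheres in this class is $2c_1(A)-2\leqslant-4$. Hence generic families of compatible almost complex structures with at most three parameters have no spheres at all; cf.~\cite[Example~2]{Kok}. In particular, the quantum product of $M$ is the cup product.

A {\it mapping torus} is a bundle $\theta:Y\to\mathbb R/2\pi\mathbb Z$ with a closed $2$-form $\Theta$ whose restriction makes each fibre symplectomorphic to $(M,\omega)$. Let $\xi$ be the vector field in the kernel of $\Theta$ with $d\theta(\xi)=1$. Its time-$2\pi$ flow gives the monodromy $\phi\in\symp(M)$. By an {\it orbit} we always mean a closed trajectory of period $2\pi$, that is, a fixed point of $\phi$. Suppose that all orbits are non-degenerate. We call an orbit even or odd according as $\det(1-d\phi)$ is positive or negative.

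Consider a bundle over a Riemann surface with a closed fibrewise symplectic form. Its {\it horizontal} spaces are the orthogonal complements of the fibres. An almost complex structure is {\it fibred} if it makes the projection holomorphic, preserves the horizontal spaces, and is compatible with the form on each fibre.

Let $J$ be a translation invariant fibred structure on $\mathbb R\times Y$, where the base has complex coordinate $s+i\theta$. A {\it cylinder from $x$ to $y$} is a $J$-holomorphic section $v$ which tends to the orbit $x$ as $s\to-\infty$ and to the orbit $y$ as $s\to+\infty$. Its energy $E(v)=\int v^*\Theta$ is positive unless $v$ is independent of $s$. Its Fredholm index is denoted by $\ind v$.

Let $\Lambda$ be the field of series $\sum a_iq^{\lambda_i}$ with $a_i\in\mathbb Z/2$ and real $\lambda_i\to+\infty$. Let $CF$ be the $\mathbb Z/2$-graded vector space over $\Lambda$ spanned by the orbits. The following is standard; see~\cite{DS,HS,PSS}, and~\cite{Se2,Se3} for this setting.

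\begin{FT*}
For a generic $J$ the following holds.
\begin{itemize}
\item[(i)] Put $dx=\sum q^{E(v)}y$, summing over all $y$ and all cylinders $v$ of index one from $x$ to $y$ modulo translation. Then $d$ is a differential of odd degree on $CF$.
\item[(ii)] Its cohomology $HF$ is a module over $H^*(M,\Lambda)$. A class in $H^p(M,\mathbb Z/2)$ acts by counting the cylinders of index $p$ for which $v(0,0)$ lies on a generic dual cycle.
\item[(iii)] If $\phi$ is Hamiltonian, then $HF\simeq H^*(M,\Lambda)$ as a $\mathbb Z/2$-graded module.
\end{itemize}
\end{FT*}

We write $c^v$ for the first Chern class of the vertical tangent bundle of a fibration.

\begin{lemma}
\label{Flux}
If $[\Theta]=-c^v$ on $Y$ and $\phi$ is symplectically isotopic to the identity, then $\phi$ is Hamiltonian.
\end{lemma}
\begin{proof}
An isotopy gives a symplectic trivialisation $Y\simeq S^1\times M$. In it $c^v$ is pulled back from $M$, while the K\"unneth component of $[\Theta]$ in $H^1(S^1)\otimes H^1(M)$ is, up to sign, the flux of the isotopy. So the flux vanishes, and $\phi$ is Hamiltonian by~\cite[Chapter~10]{MS1}.
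\end{proof}

\subsection{Planes in a fibration with a singular fibre}
\label{PlaneSect}
Let $p:W\to\mathbb C$ be a proper map from a $6$-manifold, which is a submersion over $\mathbb C\setminus\{0\}$. Let $\Theta$ be a closed $2$-form making each fibre over $z\ne0$ symplectomorphic to $(M,\omega)$. Suppose that for large $|z|$ the pair $(W,\Theta)$ is the positive end of $\mathbb R\times Y$, with $z=e^{s+i\theta}$ and $Y$ as above. Let $\nu$ be an area form on $\mathbb C$ equal to $ds\wedge d\theta$ at infinity. Suppose that $\Theta+p^*\nu$ is symplectic, and that $J_0$ is a compatible almost complex structure, fibred over $\mathbb C\setminus\{0\}$ and translation invariant on the end.

We consider compatible structures $J$ which are fibred and translation invariant on the end, but need not be fibred elsewhere. A {\it plane} is a $J$-holomorphic map $u:\mathbb C\to W$ asymptotic to an orbit $x$, taken up to reparametrisation. The end of $W$ is modelled on the stable Hamiltonian structure $(\Theta,d\theta)$, so the Fredholm theory of~\cite{We} applies. We put
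\begin{equation}
\label{Index}
E(u)=\int u^*\Theta,\qquad \ind u=\mu(x)+2c_1(u^*TW).
\end{equation}
Here the Conley--Zehnder index $\mu(x)$ is taken in a trivialisation of the vertical bundle along $x$, and the Chern number is relative to this trivialisation and $\partial_s$. Both expressions make sense for smooth maps with the same asymptotics. They are additive when a cylinder is attached, and $\ind u$ has the parity of $x$.

Every closed trajectory of $\xi$ has positive degree over the circle, and $d\theta$ is closed. Hence the compactness theorem of~\cite{BEHWZ}, see also~\cite{We}, takes the following form.

\begin{CT*}
Let $J_l\to J$ in the $C^\infty$-topology, and let $u_l$ be $J_l$-planes of bounded energy asymptotic to $x$. Then a subsequence converges to a connected configuration formed by one $J$-plane, a possibly empty chain of cylinders ending at $x$, and finitely many spheres. For large $l$ this configuration has the relative homology class of $u_l$.
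\end{CT*}

\begin{lemma}
\label{Generic}
There are structures $J$ arbitrarily close to $J_0$, generic on the end in the sense of Floer's theorem, such that all planes are regular and, for each value of the energy:
\begin{itemize}
\item[(i)] there are finitely many planes of index zero;
\item[(ii)] the planes of index one form the interior of a compact $1$-manifold, whose boundary consists of the matching pairs of a plane of index zero and a cylinder of index one modulo translation.
\end{itemize}
\end{lemma}
\begin{proof}
Fix a small $a>0$. First perturb $J_0$ through fibred structures over $|z|>a/2$, so that it is generic on the end and no fibre over $|z|\geqslant a$ contains a sphere. Then make a generic compatible perturbation in the open set $O=\{|p|<a\}$.

Every non-constant sphere meets $O$, since otherwise its projection to $\mathbb C$ is holomorphic, hence constant. Every plane meets $O$, since its projection has degree one; for the same reason it is not multiply covered. So all planes and all simple spheres have injective points in $O$. The usual transversality arguments~\cite{MS2,We} make them regular and make their evaluation maps mutually transverse. In particular, planes have non-negative index. Simple spheres in a class $A$ form a manifold of dimension $2c_1(A)$, so all spheres have $c_1\geqslant0$. Non-trivial cylinders have positive index, and there are no spheres in $\mathbb R\times Y$.

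Consider a limit of planes of index at most one. By additivity of the index, its plane has index at most one and all its spheres have $c_1=0$. Such planes sweep out a set of dimension at most three, and such spheres a set of dimension two. By transversality these sets are disjoint. Since the limit is connected, it has no spheres. What remains is a single plane or, in index one, a pair as in~(ii). Conversely, each such pair is the limit of exactly one end, by the standard gluing theorem at a simple non-degenerate orbit.
\end{proof}

\subsection{Hamiltonian fibrations over the sphere}
\label{SeidelSect}
Let $P\to S^2$ be a symplectic bundle whose fibre is deformation equivalent to $(M,\omega)$. It is {\it Hamiltonian} if the class of the fibrewise form extends to $P$; then $P$ is symplectic by Thurston's construction~\cite[Chapter~6]{MS1}. Suppose that this holds, and use real coefficients. Let $\iota:M\to P$ be the inclusion of a fibre, $\iota_!$ its Gysin map, and $F=\iota_!1$. By the Wang sequence the kernel of $\iota^*$ is the image of $\iota_!$.

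We define the quantum product of $P$ over the Novikov ring of $H_2(P,\mathbb Z)/\mathrm{torsion}$, which is an integral domain. Only classes $A$ with $F(A)\geqslant0$ contribute. Those with $F(A)=0$ are called {\it vertical}, and they alone define the vertical product $*_v$. For a class $\sigma$ with $F(\sigma)=1$ define an operator $N_\sigma$ on $H^*(P)$ by the genus zero Gromov--Witten invariants
$$
\int_PN_\sigma(\alpha)\cup\beta=\langle\alpha,\beta\rangle_\sigma,
$$
and put $S_\sigma=\iota^*N_\sigma\iota_!$. This operator on $H^*(M)$ has degree $-2c^v(\sigma)$. We use two facts.
\begin{itemize}
\item[(a)] For $x\in H^2(P)$ and $\alpha\in H^*(M)$ one has $x*_v\iota_!\alpha=\iota_!(\iota^*x\cup\alpha)$. This is~\cite[Proposition~1.6]{McD1}, since the quantum product of the fibre is undeformed.
\item[(b)] The Seidel operator $S=\sum S_\sigma e^\sigma$ has non-zero determinant. Indeed, its specialisation to the Novikov ring used in~\cite{Se1} and~\cite[Section~2]{McD1} is invertible.
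\end{itemize}

\subsection{Stable and semistable models}
We use the terminology of~\cite{KM} for singularities of pairs.

\begin{RT*}
After a finite base change, a family over $T\setminus\{0\}$ has the following extensions over a neighbourhood of $0$.
\begin{itemize}
\item[(i)] A stable model $X$: it is normal, the central fibre $X_0$ is reduced, the pair $(X,X_0)$ is log canonical, and $K_X$ is $\mathbb Q$-Cartier and relatively ample. This model is unique and commutes with further base change.
\item[(ii)] A semistable model $Z$ with a morphism $\pi:Z\to X$, which is an isomorphism away from the central fibre, and a $\pi$-ample divisor supported on $Z_0$.
\end{itemize}
\end{RT*}

For~(i) see~\cite{KSB} and~\cite[Chapter~7]{KM}. Part~(ii) follows by applying Hironaka's resolution and then the semistable reduction of~\cite{KKMS}. Apart from the base change, both blow up ideals which are trivial away from the central fibre, and this gives the $\pi$-ample divisor.

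\section{The proofs}
We start with the setting of Theorem~\ref{Gap}, and shrink $\Delta$ whenever needed. Since ampleness is an open condition, we may suppose that $b_1<b_2$. Fix $\eta>0$ such that
\begin{equation}
\label{Eta}
b_2<b_1+1-\eta.
\end{equation}

Our first task is to choose a convenient $2$-form. Let $\Omega_Z$ be a K\"ahler form in the class $K_Z-\sum b_iZ_i$. Let $s_i$ be a section of $\mathcal O(Z_i)$ defining $Z_i$, and choose Hermitian metrics with $|s_i|\leqslant1$. For $\tau>0$ let $\psi_\tau$ be a smooth convex function on $[0,\infty)$, constant near $0$, with $\psi_\tau(a)=a$ for $a\geqslant\tau$. Put $\psi_0(a)=a$, and consider
\begin{equation}
\label{Form}
\Omega_Z+\delta\sum_idd^c\psi_\tau(|s_i|).
\end{equation}
For $\tau=0$ we use this form only on $Z\setminus Z_0$. The function $a\mapsto\psi_\tau(e^a)$ is convex, and its derivative lies in $[0,1]$ for $a\leqslant0$. The form $dd^c\log|s_i|$ on $Z\setminus Z_i$ extends smoothly to $Z$. So we can fix $\delta>0$, independent of $\tau$, such that each added term in~\eqref{Form} is at least $-\Omega_Z/2m$. Then~\eqref{Form} is K\"ahler.

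A {\it regular chart} is a holomorphic chart $(t,w)$ centred at a smooth point of $Z_0$, in which $t=f$ ranges over a disc and $w$ over a ball in $\mathbb C^2$. For $k=1,2$ choose disjoint regular charts centred on $Z_k$; we call them {\it special}. We flatten~\eqref{Form} near their centres.

In a special chart the form~\eqref{Form} has the potential $\Phi=\varphi+\delta\sum\psi_\tau(|s_i|)$, where $dd^c\varphi=\Omega_Z$. As $t,\tau\to0$ it converges uniformly to a smooth strictly plurisubharmonic function of $w$. Add a pluriharmonic polynomial to $\varphi$, and shrink and rescale the ball, so that this limit vanishes at $0$ and is at least $2c|w|^2$ for $|w|\leqslant1$, with $c>0$. Now replace $\Phi$ by a regularised maximum of
$$
\Phi\qquad\text{and}\qquad c|w|^2+c/2,
$$
which is the true maximum where they differ by at least $c/4$. For small $t$ and $\tau$ it equals $\Phi$ near $|w|=1$, and equals the second function near $w=0$. Both functions are plurisubharmonic, and strictly so along the fibres. The regularised maximum inherits these properties.

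Denote the resulting form by $\Omega_\tau$. For small $\tau>0$ it is a smooth closed semipositive $(1,1)$-form in the class $K_Z-\sum b_iZ_i$. It is positive on complex lines in the kernel of $df$, and equals $c\,dd^c|w|^2$ near the discs $\{w=0\}$ of the special charts. Put $Y_r=\{|f|=r\}$ and $\theta=\arg f$. If $\tau$ is small compared with $r$, then $\Omega_\tau=\Omega_0$ near $Y_r$.

\begin{lemma}
\label{Orbits}
There is a finite collection of regular charts such that, for all small $r$, every orbit of $(Y_r,\Omega_0)$ lies in one of them. In these charts
\begin{equation}
\label{Small}
\xi=\partial_\theta+O(r),\qquad d^c\Phi_0(\xi)=O(r),
\end{equation}
where $\Phi_0$ is the local potential of $\Omega_0$ given by the construction. The first estimate also holds for the derivatives in $w$.
\end{lemma}
\begin{proof}
Since $Z_0$ is compact, it is enough to study the trajectories which start near a given point of $Z_0$.

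Suppose first that the point is smooth. Take a regular chart around it, which either lies in a special chart or misses the set where~\eqref{Form} was modified. There $\Phi_0$ is a smooth function of $|t|$, $\mathrm{Re}\,t$, $\mathrm{Im}\,t$ and $w$. Its complex Hessian $(g_{a\bar b})$ in $w$ stays positive definite up to $t=0$. The function $t\partial_t\Phi_0$ and all its derivatives in $w$ are $O(|t|)$. The horizontal lift of $t\partial_t$ is
$$
t\partial_t-\sum_{a,b}g^{a\bar b}\,\partial_{\bar w_b}(t\partial_t\Phi_0)\,\partial_{w_a}.
$$
This gives~\eqref{Small}. In particular, a trajectory starting near the centre stays in the chart for time $2\pi$.

Now suppose that the point lies on $l\geqslant2$ components. We show that no orbit passes near it. Choose coordinates with $f=z_1\cdots z_l$, and pass to the branched cover $z_j=\zeta_j^2$, $j\leqslant l$. The norm of the section defining $\{z_j=0\}$ becomes $|\zeta_j|^2$ times a smooth positive function. So near the origin $\Omega_0$ lifts to a smooth K\"ahler form, invariant under each sign change $\zeta_j\mapsto-\zeta_j$. For $j\ne j'$ the Hermitian product $\langle d\zeta_j,d\zeta_{j'}\rangle$ is odd in both $\zeta_j$ and $\zeta_{j'}$, hence is $O(|\zeta_j||\zeta_{j'}|)$. With $\alpha=df/f=2\sum d\zeta_j/\zeta_j$ we obtain
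$$
d\arg\zeta_j(\xi)=\frac{\mathrm{Re}\,\langle d\zeta_j/\zeta_j,\alpha\rangle}{|\alpha|^2}
=\frac{2|d\zeta_j|^2|\zeta_j|^{-2}+O(1)}{|\alpha|^2}>0
$$
near the origin. The length of $\xi$ is $O(1/|\alpha|)=O(\min_j|\zeta_j|)$, which tends to zero with $r$. So a trajectory starting in a smaller neighbourhood stays, for time $2\pi$, in the region where this inequality holds. If it closed up, each $\arg z_j$ would increase by at least $2\pi$. But their sum increases by exactly $2\pi$, and $l\geqslant2$.
\end{proof}

Fix a small $r$ and a much smaller $\tau$, and write $Y=Y_r$ and $\Omega=\Omega_\tau$. For $k=1,2$ let $x_k\subset Y$ be the circle $\{w=0\}$ in the $k$-th special chart. Choose a $C^2$-small function $H\geqslant0$ on $Y$ which equals $\varepsilon|w|^2$ near $x_1$ and $x_2$, and is positive and generic elsewhere. Near $x_k$ the flow of the form $\Omega|_Y+dH\wedge d\theta$ is a slow rotation in $w$. Thus $x_k$ is a non-degenerate orbit, and by genericity so are all other orbits. From now on orbits refer to this form. Since $H$ is small, they still lie in the charts of Lemma~\ref{Orbits}.

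Next we attach a cylindrical end. Define $\kappa:\mathbb C\to\Delta$ by $\kappa(z)=h(|z|)z/|z|$, where $h$ is smooth and non-decreasing, $h(a)=a$ for $a\leqslant r/2$, and $h(a)=r$ for $a\geqslant2r$. Let $p:W\to\mathbb C$ be the pull-back of $Z$ under $\kappa$. Let $\chi$ be a smooth non-decreasing function of $|z|$, equal to $0$ for $|z|\leqslant2r$ and to $1$ for $|z|\geqslant3r$. Put
$$
\Theta=\kappa^*\Omega+d(\chi H\,d\theta).
$$
Let $J_0$ be the fibred structure which restricts to the given complex structure on each fibre. Near the central fibre it is the complex structure of $Z$, because $\Omega$ has type $(1,1)$. The form $\Omega$ is semipositive, the Jacobian of $\kappa$ is non-negative, and $\chi'H\geqslant0$. Therefore
\begin{equation}
\label{Positive}
\Theta(V,J_0V)\geqslant0\qquad\text{for all }V\in TW.
\end{equation}
The inequality is strict for non-zero $V$ in the kernel of $dp$, and over $\mathbb C\setminus\{0\}$ equality forces $V$ to be horizontal. Thus we are in the situation of Section~\ref{PlaneSect}.

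We say that a smooth map $u:\mathbb C\to W$ asymptotic to an orbit has {\it type $k$} if its intersection number with $Z_i$ is $1$ for $i=k$ and $0$ otherwise.

\begin{lemma}
\label{Degree}
If $r$ and $H$ are small enough, there are real numbers $\deg x$, one for each orbit, with the following properties.
\begin{itemize}
\item[(i)] $\ind u=\deg x-2b_k-2E(u)$ for a map $u$ of type $k$ asymptotic to $x$.
\item[(ii)] $\ind v=\deg y-\deg x-2E(v)$ for a cylinder $v$ from $x$ to $y$.
\item[(iii)] $\deg x>2b_1-2\eta$ for every orbit, and $\deg x>2b_1+1-2\eta$ for every odd orbit.
\end{itemize}
\end{lemma}
\begin{proof}
For each orbit $x$ choose a chart of Lemma~\ref{Orbits} containing it. The chart meets only one component $Z_i$. Let $u_x$ be a smooth section of $W$ lying over this chart and equal to $x$ on the end. It has type $i$. Define
$$
\deg x=\ind u_x+2b_i+2E(u_x).
$$
If $u$ has type $k$, the class $A=u-u_x\in H_2(W)$ satisfies
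$$
\ind u-\ind u_x=-2K_Z\cdot A,\qquad E(u)-E(u_x)=K_Z\cdot A-b_k+b_i.
$$
This gives~(i). Attaching a cylinder does not change the type, so~(ii) follows by applying~(i) to $u_x$ with $v$ attached.

Trivialise the vertical bundle by the coordinates $w$. The relative Chern number of $u_x^*TW$ is then that of the base, namely $1$. So $\ind u_x=\mu(x)+2$ by~\eqref{Index}. By~\eqref{Small} the linearised flow along $x$ stays close to the identity. It is therefore homotopic, with fixed ends, to the flow of a small non-degenerate quadratic Hamiltonian on $\mathbb R^4$, and $|\mu(x)|\leqslant2$. Hence
\begin{equation}
\label{NonNeg}
\ind u_x\geqslant0,
\end{equation}
and $\ind u_x\geqslant1$ if $x$ is odd. Finally, Stokes' theorem gives $E(u_x)=\int_x(d^c\Phi_0+H\,d\theta)$. By~\eqref{Small} its absolute value is less than $\eta$ for small $r$ and $H$. Since $b_i\geqslant b_1$, this proves~(iii).
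\end{proof}

\begin{lemma}
\label{Leading}
One has $\deg x_k=2b_k$ for $k=1,2$, and these orbits are even. If $J$ is close enough to $J_0$, then:
\begin{itemize}
\item[(i)] for $k=1,2$ exactly one plane of index zero and type $k$ is asymptotic to $x_k$;
\item[(ii)] no plane of index zero and type $2$ is asymptotic to $x_1$.
\end{itemize}
\end{lemma}
\begin{proof}
The section $u_k=\{w=0\}$ over the $k$-th special chart is horizontal. It is a $J_0$-plane of type $k$ and of zero energy. Near it
$$
\Theta=c\,dd^c|w|^2+d(\chi\varepsilon|w|^2d\theta),
$$
and the Cauchy--Riemann equation for sections is linear in $w$. So it coincides with the normal linearised equation at $u_k$. A solution which decays at infinity has zero energy by Stokes' theorem, hence is horizontal by~\eqref{Positive}. Parallel transport preserves $|w|$, so the solution vanishes. Thus the normal linearised operator is injective. Its index is $\ind u_k$, which is non-negative by the computation leading to~\eqref{NonNeg}. So $u_k$ is regular of index zero. It follows that $x_k$ is even, and Lemma~\ref{Degree}(i) gives $\deg x_k=2b_k$.

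By the same lemma the planes in~(i) have energy $0$, and those in~(ii) have energy $b_1-b_2<0$. Take a sequence of such planes for structures $J_l\to J_0$, and pass to a limit. By~\eqref{Positive} each component of the limit has non-negative energy. This proves~(ii).

In case~(i) every component has zero energy. A $J_0$-sphere lies in a fibre, so it has positive energy unless it is constant. Non-trivial cylinders also have positive energy. So the limit is a single plane. Its projection to $\mathbb C$ is holomorphic of degree one, so it is a section, and this section is horizontal over $\mathbb C\setminus\{0\}$. It is asymptotic to $x_k$, and hence equals $u_k$. Since $u_k$ is regular, the implicit function theorem gives~(i).
\end{proof}

\paragraph{Proof of Theorem~\ref{Gap}.}
Choose $J$ as in Lemmas~\ref{Generic} and~\ref{Leading}. For $k=1,2$ put
$$
\gamma_k=\sum_uq^{E(u)}x(u)\in CF^{\mathrm{even}},
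$$
where $u$ runs over the planes of index zero and type $k$, and $x(u)$ is the asymptotic orbit. By Lemma~\ref{Degree}(i) the energy is determined by the index, the type and the orbit. So the sum is finite. Breaking off a cylinder preserves the type. Thus Lemma~\ref{Generic}(ii), applied to planes of type $k$, shows that $d\gamma_k=0$.

We claim that no cylinder of positive index ends at $x_1$ or $x_2$. Let $v$ be such a cylinder from $x$ to $x_k$. Either $\ind v\geqslant2$, or $\ind v=1$ and $x$ is odd. In both cases Lemma~\ref{Degree} gives
$$
2b_k=\deg x_k\geqslant\deg x+\ind v>2b_1+2-2\eta,
$$
which contradicts~\eqref{Eta}.

Let $\ell_k:CF\to\Lambda$ be the coefficient of $x_k$. By the claim, $\ell_k$ vanishes on the image of $d$ and on the images of the chain maps by which $H^2(M)$ and $H^4(M)$ act. So it defines a functional on
$$
Q=HF^{\mathrm{even}}\big/\left(H^2(M,\Lambda)+H^4(M,\Lambda)\right)HF^{\mathrm{even}}.
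$$
By Lemma~\ref{Leading} we have $\ell_1(\gamma_1)=\ell_2(\gamma_2)=1$ and $\ell_1(\gamma_2)=0$. Hence $\dim Q\geqslant2$.

Now suppose that the monodromy is symplectically isotopic to the identity. On $Y$ the classes of the $Z_i$ vanish, so $[\Theta]=-c^v$. By Lemma~\ref{Flux} the monodromy is Hamiltonian. Floer's theorem then gives $Q\simeq H^0(M,\Lambda)=\Lambda$, a contradiction.
\qed

\medskip
The next two lemmas deal with Du Val singularities and with compact bases.

\begin{lemma}
\label{WDVV}
Let $P\to S^2$ be a Hamiltonian fibration as in Section~\ref{SeidelSect}, and let $x\in H^2(P,\mathbb R)$. Suppose that $(\iota^*x)^2=0$ or that $x=c^v$. Then $\langle x,x,x\rangle_A=0$ for every vertical class $A$. In particular, $\int_Px^3=0$.
\end{lemma}
\begin{proof}
Let $L$ be the operator $x*_v$ on $H^*(P)$, and let $L_M$ be the operator $\iota^*x\,\cup$ on $H^*(M)$. Fact~(a) and its adjoint read $L\iota_!=\iota_!L_M$ and $\iota^*L=L_M\iota^*$. Put
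$$
N=\sum N_\sigma e^\sigma,\qquad N'=\sum x(\sigma)N_\sigma e^\sigma,\qquad S'=\iota^*N'\iota_!.
$$
Expand quantum multiplication according to the value of $F$ on the curve class. By the divisor axiom, multiplication by $x$ is $L+N'+\dots$, and multiplication by $F$ is $\iota_!\iota^*+N+\dots$. These operators commute. The terms of order one give
$$
LN+N'\iota_!\iota^*=\iota_!\iota^*N'+NL.
$$
Composing with $\iota_!$ and using $\iota^*\iota_!=0$, we obtain
\begin{equation}
\label{Key}
LN\iota_!=N\iota_!L_M+\iota_!S'.
\end{equation}
Applying $\iota^*$ shows that $L_M$ commutes with $S$. Since $L_M$ involves no Novikov variables, it commutes with each $S_\sigma$, and hence with $S'$. We iterate~\eqref{Key} and use $L_M^3=0$ to get
$$
L^3N\iota_!=3\,\iota_!L_M^2S'.
$$

The right-hand side vanishes. This is clear if $(\iota^*x)^2=0$. In general the operator $L_M^2S_\sigma=S_\sigma L_M^2$ kills classes of positive degree and takes values in $H^4(M)$. So it is zero unless $S_\sigma$ has degree zero, that is, unless $c^v(\sigma)=0$. If $x=c^v$, such classes $\sigma$ do not contribute to $S'$.

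We also have $L^3\iota_!=\iota_!L_M^3=0$. By fact~(b) the images of $N\iota_!$ and $\iota_!$ span $H^*(P)$ over the fraction field of the Novikov ring. Therefore $L^3=0$, and
$$
\sum_{F(A)=0}\langle x,x,x\rangle_A\,e^A=\int_PL^3(1)=0.
$$
The class $A=0$ gives the last statement.
\end{proof}

\begin{lemma}
\label{DuVal}
Let $X\to\Delta$ be the stable model of a family with trivial symplectic monodromy. If $X_0$ has at most Du Val singularities, then it is smooth.
\end{lemma}
\begin{proof}
Suppose that $X_0$ is singular. After a base change there is a simultaneous resolution $\tilde X\to X$ in the analytic category~\cite[Theorem~4.28]{KM}. The map $\tilde X\to\Delta$ is a proper submersion, its fibres over $t\ne0$ are those of $X$, and $\tilde X_0$ is the minimal resolution of $X_0$. Let $\Gamma\subset\tilde X_0$ be one of the $(-2)$-curves.

A pluricanonical embedding of $X$ gives semipositive forms $\omega_t$ on $\tilde X_t$ in the class $K$, which are K\"ahler for $t\ne0$. Extend a K\"ahler form on $\tilde X_0$ to a smooth family $\beta_t$ of closed forms with constant cohomology class. On a small closed disc $D$ around $0$ these forms tame the complex structures.

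Since the monodromy is trivial, we can glue a product to $\tilde X|_D$ and obtain a smooth bundle $P\to S^2$, on which the $\omega_t$ extend to forms that are symplectic for all $t\in S^2\setminus\{0\}$. Extend the complex structures from $D$ to $\omega_t$-compatible almost complex structures $J_t$. Extend the $\beta_t$ to closed forms with locally constant class. For small $\varepsilon>0$ the forms $\omega_t+\varepsilon\beta_t$ tame $J_t$ for all $t\in S^2$. They make $P$ a symplectic bundle.

Every class in $H^2(M,\mathbb R)$ extends to $P$. To see this we use Blanchard's argument. Let $\partial$ be the derivation of degree $-1$ in the Wang sequence. It kills $K=-\iota^*c^v$. For $\alpha\in H^1(M)$ the relation $\partial(\alpha K^2)=0$ gives $\partial\alpha=0$. For $y\in H^2(M)$ the relation $\partial(yK\alpha)=0$ then gives $(\partial y)K\alpha=0$ for all $\alpha$. So $\partial y=0$ by the hard Lefschetz theorem. In particular, $P$ is Hamiltonian and $H_2(M,\mathbb R)$ injects into $H_2(P,\mathbb R)$.

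Choose an almost complex structure on $P$ which restricts to $J_t$, makes the projection holomorphic, and agrees with that of $\tilde X$ near $\tilde X_0$. Thurston's form tames it when the area of the base is large. A stable map in the class $[\Gamma]$ lies in one fibre. This fibre is $\tilde X_0$, because $K\cdot\Gamma=0$ while $\omega_t$ tames $J_t$ for $t\ne0$. Its image consists of $(-2)$-curves, whose classes are linearly independent. So the stable map is $\Gamma$ itself.

Thus the moduli space of unmarked curves in the class $[\Gamma]$, which has expected dimension zero, is a single embedded curve. Its contribution $n_\Gamma$ is the local degree of the Kuranishi map from $H^0$ to $H^1$ of the normal bundle of $\Gamma$ in $\tilde X$. This is a holomorphic map between spaces of equal dimension with an isolated zero, so $n_\Gamma\geqslant1$.

Finally, let $x\in H^2(P,\mathbb R)$ extend $K+\lambda\Gamma$, where $2\lambda^2=K^2$. Then $(\iota^*x)^2=0$, while $\langle x,x,x\rangle_{[\Gamma]}=n_\Gamma(-2\lambda)^3\ne0$. This contradicts Lemma~\ref{WDVV}.
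\end{proof}

\paragraph{Proof of Theorem~\ref{Main}.}
A base change replaces the monodromy by a positive power, and a family over a disc has trivial monodromy. So potentially good reduction implies finite order.

Conversely, suppose that the order is finite. After a base change the monodromy is trivial and we have models $\pi:Z\to X$ as in the reduction theorem. Write
$$
K_Z=\pi^*K_X+\sum a_iZ_i,
$$
with $a_i=0$ for the components which are not $\pi$-exceptional. Since $\pi^*X_0=\sum Z_i$, the number $a_i$ is the log discrepancy of $Z_i$ with respect to $(X,X_0)$. Hence $a_i\geqslant0$.

Let $\sum d_iZ_i$ be $\pi$-ample. For small rational $\varepsilon>0$ the class
$$
\pi^*K_X+\varepsilon\sum d_iZ_i=K_Z-\sum(a_i-\varepsilon d_i)Z_i
$$
is relatively ample. If two of the $a_i$ were less than $1$, then for small $\varepsilon$ the two smallest of the numbers $a_i-\varepsilon d_i$ would differ by less than $1$. This is excluded by Theorem~\ref{Gap}. So $X_0$ is irreducible and, if $Z_1$ is its strict transform, $a_i\geqslant1$ for all $i\ne1$.

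The sum on the right of
$$
K_Z+Z_1=\pi^*(K_X+X_0)+\sum_{i\ne1}(a_i-1)Z_i
$$
is therefore effective. As $Z$ and $Z_1$ are smooth, the pair $(X,X_0)$ is purely log terminal. Hence $X_0$ is normal~\cite[Proposition~5.51]{KM}. Restricting the formula to $Z_1$ and using adjunction, we see that the resolution $Z_1\to X_0$ has non-negative discrepancies. So the singularities of the surface $X_0$ are canonical, that is, Du Val. By Lemma~\ref{DuVal} it is smooth. Its canonical class is ample by the definition of the stable model.
\qed

\paragraph{Proof of Theorem~\ref{Global}.}
We first show that all fibres are isomorphic. Any two points of $B$ are joined by a chain of irreducible curves. Normalising them and passing to finite \'etale covers, we may suppose that $B$ is a smooth curve and $\rho$ is trivial. By Theorem~\ref{Main} there is potentially good reduction at every puncture. So after a further finite cover the family extends to a family $X\to T$ over a smooth projective curve. Its monodromy is still trivial, since $\pi_1(B)\to\pi_1(T)$ is surjective.

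The symplectic bundle $X\to T$ is thus trivial over the $1$-skeleton of $T$. Hence it is pulled back from a symplectic bundle $P\to S^2$ by a map of degree one. The class $-c^v$ extends $[\omega]$, so $P$ is Hamiltonian. Lemma~\ref{WDVV} gives
$$
K_{X/T}^3=-\int_P(c^v)^3=0.
$$
By Schumacher's theorem~\cite{Sch}, the K\"ahler--Einstein metrics of the fibres induce a metric on $K_{X/T}$ whose curvature is semipositive, and is positive over every point where the Kodaira--Spencer map is non-zero. So the Kodaira--Spencer map vanishes identically, and the fibres are isomorphic.

Now return to the original base. The scheme $I=\mathrm{Isom}_B(B\times M,X)$ is finite and unramified over $B$, as for any two canonically polarised families~\cite{Vie}. All its fibres have $|\mathrm{Aut}(M)|$ points and $B$ is reduced, so $I\to B$ is \'etale. The family is a product over $I$. If $B$ is simply connected, each connected component of $I$ maps isomorphically onto $B$.
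\qed

\paragraph{Proof of Corollary~\ref{MCG}.}
The space $\mathcal M$ is quasi-projective and has a finite cover which carries a family~\cite{Vie}. By Moser's theorem all surfaces in $\mathcal M$ are symplectomorphic to $M$. If $\mathcal M$ is not a point, we obtain a non-isotrivial family, and Theorem~\ref{Global} gives~(i). If $\mathcal M$ is not compact, the cover contains a closed curve which is not complete. At a puncture of its normalisation the classifying map has no limit in $\mathcal M$. So the family does not have potentially good reduction there, and Theorem~\ref{Main} gives~(ii).
\qed

\end{document}
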